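\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=22mm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{mtheorem}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{example}{Example}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\lv}{\mathfrak{l}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\uu}{\mathfrak{u}}
\newcommand{\ag}{\widehat{\g}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\aL}{\widehat{\mathcal{L}}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\W}{\mathsf{W}}
\newcommand{\V}{\mathsf{V}}
\newcommand{\Lk}{\mathsf{L}_k(\g)}
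\newcommand{\U}{\mathsf{U}}
\newcommand{\Q}{\mathsf{Q}}
\newcommand{\sfn}{\mathsf{s}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Coind}{Coind}
\DeclareMathOperator{\GK}{GKdim}

\title[Relaxed modules and simple W-algebras]{Relaxed highest-weight modules of arbitrary rank:\\ characters and simple W-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Kawasetsu and Ridout showed that the relaxed highest-weight characters of admissible-level $\mathfrak{sl}_2$ and $\mathfrak{osp}(1|2)$ are minimal model characters multiplied by free-field factors. We prove such a factorisation for every simple relaxed highest-weight module, over every simple Lie algebra and basic Lie superalgebra, at every level and in both the Neveu--Schwarz and Ramond sectors. The minimal model character is replaced by that of a simple W-algebra module. The formula extends to simple top spaces that are not weight modules, where all nilpotent orbits occur. For Lie algebras, we also prove that every quantum hamiltonian reduction of a simple affine vertex algebra is zero or simple, as conjectured by Kac, Roan and Wakimoto. Relaxed modules over a simple affine vertex algebra are therefore governed by modules over \emph{simple} W-algebras.
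\end{abstract}

\maketitle

\section{Introduction}

A relaxed highest-weight module over an affine algebra is generated by a weight vector that the positive modes annihilate. Its character is needed to study modularity and fusion in logarithmic conformal field theory. Kawasetsu and Ridout \cite{KR1} computed these characters for $\mathfrak{sl}_2$ and $\mathfrak{osp}(1|2)$ in two steps. They first expressed the string functions as limits of string functions of highest-weight modules. At admissible levels, they then recognised the limits as Virasoro or $N=1$ minimal model characters, up to a free-field factor. This confirmed a conjecture of Creutzig and Ridout \cite{CR}; see also Adamovi\'c's construction \cite{Ada}.

The simple relaxed modules of higher rank were classified in \cite{KR2}. The most general character formula that we know of is Kawasetsu's \cite{Kaw}. It treats $\mathfrak{sl}_{n+1}$ at non-critical levels, with cuspidal top spaces, and expresses the string function through a simple module over the universal minimal W-algebra. For $\mathfrak{sl}_3$ at admissible levels of denominator $2$, it is shown there that modules over the simple affine vertex algebra give modules over the simple W-algebra. The proof uses twisted localisation and Arakawa's irreducibility theorem \cite{A11}. The latter assumes a good even grading, which is already unavailable for the minimal nilpotent of $\mathfrak{sp}_4$.

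Our aim is to remove the restrictions on the algebra, the level and the top space. Passing from universal to simple W-algebras, as the minimal models of rank $1$ suggest one should, requires the conjecture \cite{KRW,KW08} that the reduction $H_f(\Lk)$ of the simple affine vertex algebra is zero or simple. This has been proved for minimal $f$ \cite{A05}, for principal $f$ \cite{A07,DR} and in some other special cases. The general statement is still used as a hypothesis in recent work such as \cite{SYZ}. We prove it for all simple Lie algebras.

\subsection{Main results}

Let $\g$ be a simple Lie algebra or a basic classical simple Lie superalgebra. Fix a level $k\in\CC$, which may be critical, and a sector. Let $\lv$ be a Levi subalgebra of the horizontal subalgebra, possibly all of it, and let $\Q_\lv\subseteq\Q$ be the root lattices of $\lv$ and $\g$. A simple $\lv$-module $N$ determines a simple $\ag$-module $\aL(N)$, see Section~\ref{sec:rel}. It is a direct sum of finitely generated $\lv$-modules $\aL(N)_{\beta,n}$. Here $\beta\in\Q/\Q_\lv$ and $n\in\frac12\ZZ_{\geq0}$ record the weight and conformal weight relative to $N$. Using good filtrations, we form the series of relative multiplicities
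\begin{equation}\label{eq:defs}
\sfn[N]=\sum_{\beta,n}\ \lim_{i\to\infty}\frac{\dim\,(\aL(N)_{\beta,n})_{\leq i}}{\dim N_{\leq i}}\ z^\beta q^n .
\end{equation}

Every simple relaxed highest-weight module is $\aL(N)$ for some $\lv$ and some \emph{cuspidal} $N$ (Lemma~\ref{lem:cusp}). The weights of such an $N$ form a coset $\lambda+\Q_\lv$ and have a common multiplicity $\deg N$. The string function $\sfn_\nu$ is the coefficient of $z^\nu$ in the character, with ground states placed at $q^0$.

\begin{mtheorem}\label{m1}
The series $\sfn[N]$ exists and depends only on the annihilator of $N$ in $\U(\lv)$. If $N$ is cuspidal, then
\begin{equation}\label{eq:m1}
\ch\aL(N)=\deg N\cdot\sfn[N]\sum_{\nu\in\lambda+\Q_\lv}z^\nu .
\end{equation}
Moreover, let $L_\mu$ be a simple highest-weight $\lv$-module with the same annihilator as the cuspidal module $N$. Then, for all $\beta\in\Q$,
\begin{equation}\label{eq:limit}
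\sfn_{\lambda+\beta}\bigl[\aL(N)\bigr]=\deg N\cdot\lim_{i\to\infty}
\frac{\sum_{|\nu|\leq i}\sfn_{\mu+\beta+\nu}\bigl[\aL(L_\mu)\bigr]}{\sum_{|\nu|\leq i}\dim L_\mu(\mu+\nu)} .
\end{equation}
Here $\nu$ runs over $\Q_\lv$ and $|\nu|$ is its $\ell^1$-norm in the basis of simple roots.
\end{mtheorem}

Such a $\mu$ always exists \cite{Duf,Mus}, and $\aL(L_\mu)$ is a simple highest-weight $\ag$-module. Thus \eqref{eq:limit} extends the first main theorem of \cite{KR1}.

Next, let $N_0$ be a simple quotient of $N$ over the even subalgebra $\lv_\ev$. Choose $f\in\lv_\ev$ in the dense orbit of the associated variety of $\Ann N_0$. Let $\ag^<$ be the span of the modes that create $\aL(N)$ from $N$, and let $(\ag^f)^<$ be the span of those that come from the centraliser $\g^f$. Define $Z_f$ to be the character of the supersymmetric algebra of $\ag^</(\ag^f)^<$.

\begin{mtheorem}\label{m2}
For every simple $\lv$-module $N$, there is a simple twisted $\W^k(\g,f)$-module $\mathcal{W}$, with finite-dimensional graded components and top space $E$, such that
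\begin{equation}\label{eq:m2}
\sfn[N]=\frac{\ch\mathcal{W}}{\dim E}\,Z_f .
\end{equation}
In particular, every simple relaxed highest-weight module has a character of the form
\[
\ch\aL(N)=\frac{\deg N}{\dim E}\,\ch\mathcal{W}\cdot Z_f\sum_{\nu\in\lambda+\Q_\lv}z^\nu .
\]
\end{mtheorem}

The module $\mathcal{W}$ is the BRST cohomology of $\aL(X)$, for a Whittaker module $X$ constructed from the annihilator of $N$. Its twist is specified in Section~\ref{sec:brst}. If $\lv=\g$ is a Lie algebra, then $Z_f=\prod_{n\geq1}(1-q^n)^{-\dim\mathbb{O}_f}$, where $\mathbb{O}_f$ is the orbit of $f$.

\begin{mtheorem}\label{m3}
\leavevmode
\begin{enumerate}
\item If $\g$ is a simple Lie algebra, then $H_f(\Lk)$ is zero or simple, for every nilpotent $f$ and every $k\in\CC$.
\item If $\aL(N)$ is an $\Lk$-module, then $\mathcal{W}$ is an $H_f(\Lk)$-module. When $\g$ is a Lie algebra, it is therefore a module over the simple W-algebra $\W_k(\g,f)$.
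\end{enumerate}
\end{mtheorem}

We do not prove part (1) for superalgebras. Nor do we study the submodule structure of non-simple relaxed modules, which is the subject of the third main theorem of \cite{KR1}.

\subsection{Outline}

Section~\ref{sec:rel} fixes the setting. In Section~\ref{sec:string}, we show that the normalised rank of a Shapovalov matrix depends only on the annihilator of the top space. This takes over the role played by coherent families in \cite{KR1}, and it lets us replace $N$ by a Whittaker module. Section~\ref{sec:W} computes the BRST cohomology of the resulting $\ag$-module. Section~\ref{sec:simple} proves Main Theorem~\ref{m3} by comparing the degree of a vacuum determinant of $\W^k(\g,f)$ with the affine Jantzen sums, added up over all levels. This total is evaluated in Appendix~\ref{app}.

\section{Relaxed highest-weight modules}\label{sec:rel}

\subsection{Definitions}

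Modules over superalgebras are $\ZZ_2$-graded, and $\Pi$ denotes parity reversal. Weight modules have finite-dimensional weight spaces. Fix a Cartan subalgebra $\h$ and a non-degenerate even invariant form $(\cdot,\cdot)$ on $\g$. For $\mathfrak{psl}(n|n)$, we take $\Q$ to be the root lattice of $\mathfrak{gl}(n|n)$.

The algebra $\ag$ is spanned by the central element $K$, which acts as $k$, and the modes $a_m$ with $a\in\g$. Here $m\in\ZZ$, except that $m\in\ZZ+\frac12$ for odd $a$ in the Ramond sector. The horizontal subalgebra is thus $\g$ in the Neveu--Schwarz sector and $\g_\ev$ in the Ramond sector.

Let $\xi\colon\Q\to\mathbb{R}$ be additive, with $|\xi(\alpha)|<\frac12$ for all roots $\alpha$. If $a$ has weight $\alpha$, then the \emph{height} of $a_m$ is $-m-\xi(\alpha)$. This gives a decomposition
\[
\ag=\ag^<\oplus(\lv\oplus\CC K)\oplus\ag^>
\]
into modes of positive, zero and negative height, respectively. By a Levi subalgebra, we mean an $\lv$ obtained in this way. We grade $\ag$ by $\Gamma=\Q/\Q_\lv\oplus\frac12\ZZ$, placing $a_m$ in grade $(\alpha,-m)$. The character of a $\Gamma$-graded space $Y$ is $\sum\dim Y_{\beta,n}\,z^\beta q^n$.

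For any $\lv$-module $N$, let $\Ind N=\U(\ag^<)\otimes N$ be the module induced by letting $\ag^>$ act as zero. Let $\Coind N=\bigoplus_\gamma\Hom(\U(\ag^>)_{-\gamma},N)$ be the graded module coinduced by letting $\ag^<$ act as zero.

\begin{definition}
$\aL(N)$ is the image of the canonical map $\Ind N\to\Coind N$.
\end{definition}

This module is generated by $N$, and none of its non-zero vectors of positive height is annihilated by $\ag^>$. It is therefore simple if $N$ is.

For $u\in\U(\ag^>)_{-\gamma}$ and $v\in\U(\ag^<)_\gamma$, the product $uv$ acts on $N$ as an element of $\U(\lv)$. Letting $u$ and $v$ run over bases gives a finite \emph{Shapovalov matrix} $S_\gamma$ over $\U(\lv)$, which does not depend on $N$. Its action is the $\lv_\ev$-module map
\begin{equation}\label{eq:shap}
S_\gamma\colon\U(\ag^<)_\gamma\otimes N\longrightarrow\U(\ag^>)_{-\gamma}^*\otimes N,
\qquad\text{with image}\ \aL(N)_\gamma .
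\end{equation}

\subsection{Cuspidal top spaces}

We call a simple weight $\lv$-module \emph{cuspidal} if every even root vector of $\lv$ acts injectively and no component of $\lv$ is a superalgebra of type I.

\begin{lemma}\label{lem:cusp}
Every simple relaxed highest-weight module with finite-dimensional weight spaces is $\aL(N)$, for some $\lv$ and some cuspidal $N$.
\end{lemma}

\begin{proof}
The module is $\aL(N)$ for $\xi=0$, where $N$ is its space of ground states. If $N$ is the simple quotient of a module parabolically induced from $N'$, then $\aL(N)=\aL(N')$ for a small perturbation of $\xi$. We may thus assume that $N$ has no such description over a proper Levi subalgebra.

Suppose that $\lv$ has a component of type I. Then $\lv=\lv^{-1}\oplus\lv^0\oplus\lv^1$, with $\lv^{\pm1}$ odd and abelian. As $\lv^{-1}$ acts nilpotently, $N/\lv^{-1}N$ is a non-zero finitely generated $\lv^0$-module. It has a simple quotient $N'$. Hence $N$ is the socle of the module coinduced from $N'$, and so the simple quotient of the induced one. This is a contradiction. Injectivity of the even root vectors is now the theorem of Fernando \cite{Fer} and of Dimitrov, Mathieu and Penkov \cite[Sec.~3]{DMP}.
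\end{proof}

\begin{lemma}\label{lem:stringy}
If $N$ is cuspidal, then each $\aL(N)_\gamma$ is supported on a single $\Q_\lv$-coset, on which its weight multiplicities are constant.
\end{lemma}

\begin{proof}
The statement about the support is clear. An even root vector of $\lv$ acts injectively on $N$ and nilpotently on $\U(\ag^>)_{-\gamma}^*$. It therefore acts injectively on $\aL(N)_\gamma$, by \eqref{eq:shap}. Multiplicities are thus constant on cosets of the even root lattice $\Q'$ of $\lv$.

The odd part of a type II component is a simple self-dual module over the even part. Its roots therefore lie in one coset $\beta+\Q'$, with $2\beta\in\Q'$. This odd part contains an element $y$ whose square is an even root vector: take a non-isotropic root vector, or a sum of two isotropic ones whose bracket is a root vector. Then $y$ acts injectively. It maps the coset $\nu+\Q'$ to $\nu+\beta+\Q'$ and moves weights by a bounded amount. Counting dimensions over large balls shows that the multiplicity of $\nu$ is at most that of $\nu+\beta$. Since $2\beta\in\Q'$, the two are equal.
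\end{proof}

\section{Relaxed modules and their string functions}\label{sec:string}

\subsection{Rank functions}

A \emph{Sylvester rank function} on a ring $A$ is a non-negative function on matrices over $A$ that vanishes on zero matrices and satisfies $\rk1=1$,
\[
\rk SS'\leq\min\{\rk S,\rk S'\}\qquad\text{and}\qquad
\rk\begin{pmatrix}S&*\\0&S'\end{pmatrix}\geq\rk\begin{pmatrix}S&0\\0&S'\end{pmatrix}=\rk S+\rk S'.
\]
By \cite[Thm.~4]{Mal}, the rule $\varrho(A^b/SA^a)=b-\rk S$ then defines a function on finitely presented right modules. It is additive on direct sums. Moreover, $\varrho(T_3)\leq\varrho(T_2)\leq\varrho(T_1)+\varrho(T_3)$ whenever $T_1\to T_2\to T_3\to0$ is exact.

If $A$ is prime and noetherian, then its Goldie quotient ring $\mathcal{Q}$ is a ring of $r\times r$ matrices over a division ring. We write $\rk_AS$ for the rank of $S$ over this division ring, divided by $r$. For simple rings, the following lemma is due to Jaikin-Zapirain and L\'opez-\'Alvarez \cite[Prop.~4.2]{JL}. We adapt their argument, which goes back to Stafford.

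\begin{lemma}\label{lem:rank}
Let $A$ be prime and noetherian. If $\varrho(A/I)=0$ for every non-zero two-sided ideal $I$, then $\rk=\rk_A$.
\end{lemma}

\begin{proof}
We first show that $\varrho$ vanishes on finitely generated torsion modules. If not, then by noetherianity there is a torsion module $T$ with $\varrho(T)>0$ such that $\varrho$ vanishes on its proper quotients. It is faithful, since otherwise it would be a quotient of some $(A/I)^b$ with $I\neq0$.

Choose $t_1,\dots,t_n\in T$ inductively. The right ideal $R_i$ annihilating $t_1,\dots,t_{i-1}$ is non-zero, because $T$ is torsion. By faithfulness, we may pick $t_i$ with $t_iR_i\neq0$. Put $C=(t_1,\dots,t_n)A\subseteq T^n$. Filtering $T^n$ by the number of vanishing initial coordinates shows that $T^n/C$ is an iterated extension of quotients of the $T/t_iR_i$. Hence $\varrho(T^n/C)=0$, and so $n\varrho(T)\leq\varrho(C)\leq1$ for all $n$. This is a contradiction.

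Now let $T=A^b/SA^a$ and $l=r(b-\rk_AS)$, so that $T^r\otimes_A\mathcal{Q}\cong\mathcal{Q}^l$. Clearing denominators gives maps $A^l\to T^r$ and $T^r\to A^l$ with torsion cokernels. It follows that $r\varrho(T)=l$.
\end{proof}

\subsection{Shapovalov matrices}

Put $U=\U(\lv)\rtimes\ZZ_2$, so that $\lv$-modules are ordinary $U$-modules. This algebra is noetherian, and the adjoint action of $\lv_\ev$ on it is locally finite.

Two filtrations are \emph{equivalent} if each is contained in a fixed shift of the other. Consider a category of $\lv_\ev$-modules, possibly with extra structure, that is closed under images and under tensoring with finite-dimensional weight modules $V$. We call it \emph{gauged} if each object $Y$ has an exhaustive filtration by finite-dimensional subspaces $Y_{\leq i}$, given up to equivalence, with the following properties.
\begin{itemize}
\item The filtrations $(V\otimes Y)_{\leq i}$ and $V\otimes Y_{\leq i}$ are equivalent.
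\item A morphism $\phi$ raises the filtration by a bounded amount, and the filtrations $\phi(Y_{\leq i})$ and $\phi(Y)_{\leq i}$ are equivalent.
\end{itemize}
Finitely generated modules, with their good filtrations, form a gauged category. When $\lv$ has no type I component, so do the weight modules supported on finitely many $\Q_\lv$-cosets: $Y_{\leq i}$ is then the sum of the weight spaces in the ball of radius $i$, for a fixed norm on $\h^*$. A third example appears in Section~\ref{sec:whit}.

\begin{proposition}\label{prop:rank}
Let $Y\neq0$ be a $U$-module in a gauged category. Assume that:
\begin{enumerate}
\item the action map $V\otimes Y\to Y$ is a morphism, for each finite-dimensional $\ad\lv_\ev$-stable $V\subset U$;
\item $\dim Y_{\leq i+1}/\dim Y_{\leq i}\to1$;
\item $IY$ is $0$ or $Y$, for each ideal $I$ of $U$.
\end{enumerate}
Then $A=U/\Ann Y$ is prime and
\[
\lim_{i\to\infty}\frac{\dim\,(\aL(Y)_\gamma)_{\leq i}}{\dim Y_{\leq i}}=\rk_AS_\gamma\qquad\text{for all}\ \gamma\in\Gamma .
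\]
\end{proposition}

\begin{proof}
Primeness follows from (3). For a matrix $S$ over $A$ with $a$ columns, let $\rk S$ be the limit of $\dim S(Y_{\leq i}^a)/\dim Y_{\leq i}$ along a free ultrafilter. Each element of $A$ raises the filtration by a bounded amount, by (1). Hence $\rk SS'\leq\rk S$, by (2). The other axioms of a Sylvester rank function hold before taking the limit.

A non-zero ideal $I$ of $A$ is the image of $VU$, for some $V$ as in (1). Then $V\otimes Y\to Y$ is surjective, so $VY_{\leq i}$ is equivalent to $Y_{\leq i}$. The row formed by a basis of $V$ therefore has rank $1$, which means that $\varrho(A/I)=0$. Lemma~\ref{lem:rank} now gives $\rk=\rk_A$ for every ultrafilter, so the ordinary limit exists. It remains to apply this to \eqref{eq:shap} and to use (2) to pass between equivalent filtrations.
\end{proof}

\subsection{Computing the string functions}

\begin{proof}[Proof of Main Theorem~\ref{m1}]
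Proposition~\ref{prop:rank}, applied with good filtrations, shows that the coefficients of $\sfn[N]$ are the numbers $\rk_AS_\gamma$, where $A=U/\Ann N$. Suppose that the simple modules $N$ and $N'$ have the same annihilator in $\U(\lv)$. Then $N\oplus\Pi N$ and $N'\oplus\Pi N'$ have the same annihilator in $U$. Comparing minimal primes, we see that $\Ann_UN'$ is $\Ann_UN$ or $\Ann_U\Pi N$. Since \eqref{eq:defs} ignores parity, $\sfn[N']=\sfn[N]$.

If $N$ is cuspidal, we may compute the same ranks using balls. Lemma~\ref{lem:stringy} then gives \eqref{eq:m1}. Computing them for $L_\mu$, with a norm that extends $|\cdot|$, gives \eqref{eq:limit}. Hypothesis (2) holds here because the denominator in \eqref{eq:limit} is non-decreasing and eventually quasi-polynomial in $i$.
\end{proof}

\section{Relaxed modules and W-algebra characters}\label{sec:W}

\subsection{The BRST complex}\label{sec:brst}

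Complete $f$ to an $\mathfrak{sl}_2$-triple $(e,2x,f)$ in $\lv_\ev$, taking $e=x=0$ if $f=0$. Let $\g_j$ be the eigenspace of $\ad x$ with eigenvalue $j\in\frac12\ZZ$. Put $\chi=(f,\cdot)$, $\n=\g_{>0}$ and $\m=\n\cap\lv$. All of these are compatible with the $\Gamma$-grading.

The W-algebra $\W^k(\g,f)$ is the cohomology of $\V^k(\g)\otimes\mathsf{F}$ \cite{KRW}, where $\V^k(\g)$ is the universal affine vertex algebra. The free-field algebra $\mathsf{F}$ has two kinds of generators. The first are the neutral fields $\Phi_a$, $a\in\g_{1/2}$, with $[\Phi_a{}_\lambda\Phi_b]=-\chi([a,b])$. The second are the ghost pairs $\varphi_a,\varphi^a$, indexed by a homogeneous basis of $\n$. For $a\in\g_j$, the fields $a$, $\varphi_a$, $\varphi^a$ and $\Phi_a$ have conformal weights $1-j$, $1-j$, $j$ and $\frac12$. The differential $\mathsf{d}$ is the zero mode of
\[
\sum_a\pm\,\theta(a)\varphi^a+(\text{cubic ghost terms}),\qquad\theta(a)=a-\chi(a)+\Phi_a,
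\]
where $\Phi_a=0$ for $j\geq1$. The $\theta(a)$ satisfy the commutation relations of $\n$.

By \cite[Thm.~4.1]{KW04}, $\W^k(\g,f)$ is freely generated by cocycles $J^a$ of conformal weight $j+1$, where $a$ runs over bases of the $\g^f_{-j}$. The difference $J^a-a$ is a combination of normally ordered monomials in the fields of $\g_{\leq0}$ and the generators of $\mathsf{F}$. Each of these monomials has at least two factors or contains a derivative.

We expand a field of conformal weight $\Delta$ as $\sum_mY_mz^{-m-\Delta}$. The modes of the free fields attached to $a$ are given the same range of indices as $a_m$. The grades of $\Phi_{a,m}$ and $\varphi_{a,m}$ are that of $a_m$, and $\varphi^a_{-m}$ has the opposite grade. On a smooth $\ag$-module, we let the field $a$ act with modes $a_m+k(x,a)\delta_{m,0}$. This is spectral flow by $x$. The cohomologies below are then $\W^k(\g,f)$-modules twisted by $e^{2\pi i\Delta}$, composed with parity in the Ramond sector.

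Let $\mathsf{A}$ be the Weyl--Clifford algebra generated by the $\Phi_{a,0}$ with $a\in\lv\cap\g_{1/2}$.

\begin{definition}
A \emph{Whittaker module} for $\lv$ is a $\U(\lv)\otimes\mathsf{A}$-module on which $\m$, acting through $\theta$, is locally nilpotent. Whittaker modules for $\lv_\ev$ are defined in the same way, using $\m_\ev$ and the Weyl algebra $\mathsf{A}_\ev$ of the even generators.
\end{definition}

Let $\mathcal{F}=\mathcal{F}^{\mathrm{ne}}\otimes\mathcal{F}^{\mathrm{gh}}$ be the Fock module for the neutral modes of non-zero height and all the ghost modes. Its vacuum is annihilated by the modes of negative height and by the $\varphi_{a,0}$ with $a\in\m$. For a $\U(\ag)\otimes\mathsf{A}$-module $\M$ with non-negative heights, we write $H^\bullet(\M)$ for the cohomology of $\mathsf{d}$ on $\M\otimes\mathcal{F}$.

\subsection{A filtration}

We now degenerate $\ag$ to a Heisenberg algebra. This is an affine counterpart, at the level of associated graded spaces, of Losev's decomposition of $\U(\g)$ near $\chi$ \cite{Los}.

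Replace $a_m$ by $a_m-\chi(a)\delta_{m,0}$. Then give every mode of a generating field of conformal weight $\Delta$ the \emph{degree} $2\Delta-1$. Brackets do not raise the degree, so ordered monomials give bases for the terms of the resulting filtration. In the associated graded algebra, the free-field relations are unchanged, while
\begin{equation}\label{eq:heis}
[a_m,b_n]=\chi([a,b])\,\delta_{m+n,0}.
\end{equation}

By the twisted Borcherds identity, the modes of a normally ordered product are locally finite combinations of products of modes of its factors. A monomial of conformal weight $\Delta$ with $r$ factors and $s$ derivatives thus has modes of degree at most $2\Delta-2s-r$. This has two consequences.
\begin{itemize}
\item $\mathsf{d}$ preserves the filtration and has symbol $\mathsf{d}_0=\sum_{a,m}\pm\,\theta(a)_{-m}\varphi^a_m$.
\item For $a\in\g^f_{-j}$, the mode $J^a_m$ has degree at most $2j+1$ and has symbol $a_m$.
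\end{itemize}

Let $\p$ be spanned by $[e,\g]\cap\g_{\leq0}$ and the $a-\Phi_a$ with $a\in\g_{1/2}$. By $\mathfrak{sl}_2$-theory, the span of $\g$ and the $\Phi_a$ is
\begin{equation}\label{eq:split}
\g^f\oplus\theta(\n)\oplus\p .
\end{equation}
In the associated graded algebra, the modes of $\g^f$ are central. The spaces $\theta(\n)$ and $\p$ are isotropic and dual to one another.

We call a $\Gamma$-graded $\U(\ag)\otimes\mathsf{A}$-module $\M$ \emph{well filtered} if:
\begin{itemize}
\item its heights are non-negative, and only finitely many grades occur below any given height;
\item each $\M_\gamma$ is a Whittaker module;
\item it has a compatible graded filtration that is exhaustive and bounded below on each $\M_\gamma$.
\end{itemize}
Graded submodules and quotients inherit these properties. Let $\Omega(\M)\subseteq\gr\M\otimes\mathcal{F}^{\mathrm{ne}}$ be the joint kernel of the modes of $\theta(\n)$ of height $\leq0$ and those of $\p$ of height $<0$.

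\begin{proposition}\label{prop:brst}
Let $\M$ be well filtered.
\begin{enumerate}
\item $H^i(\M)=0$ for $i\neq0$, and $\gr H^0(\M)\cong\Omega(\M)$. The symbol of $J^a_m$ acts on the latter as $a_m$.
\item The Lie superalgebra cohomology $H^i(\m,\M_\gamma)$ vanishes for $i>0$.
\item If the spaces of invariants $\M_\gamma^\m$ are finite-dimensional, then $\ch\M^\m=Z_f\ch H^0(\M)$.
\end{enumerate}
\end{proposition}

\begin{proof}
The operators defining $\Omega=\Omega(\M)$ supercommute and act locally nilpotently. The algebraic Stone--von Neumann theorem therefore gives $\gr\M\otimes\mathcal{F}^{\mathrm{ne}}=B\otimes\Omega$. Here $B$ is the supersymmetric algebra on the modes of $\theta(\n)$ of height $>0$ and those of $\p$ of height $\geq0$.

The differential $\mathsf{d}_0$ acts only on $B\otimes\mathcal{F}^{\mathrm{gh}}$. This is a tensor product of complexes, one for each mode $\theta(a)_m$. The factor is a Koszul complex in one even or odd variable if the mode has positive height, and is a polynomial de Rham complex otherwise. Each has cohomology $\CC$ in degree $0$. As the filtration is exhaustive and bounded below in each grade, its spectral sequence converges. This proves (1).

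Applying the same argument to the height-zero modes alone gives (2). It also shows that $\gr(\M^\m)$ is the joint kernel in $\gr\M$ of the height-zero modes of $\theta(\n)$. Hence
\[
\gr(\M^\m)\otimes\mathcal{F}^{\mathrm{ne}}=B^+\otimes\Omega,
\]
where $B^+\subseteq B$ is generated by the modes of positive height. By \eqref{eq:split}, $\ch B^+=Z_f\ch\mathcal{F}^{\mathrm{ne}}$. This proves (3).
\end{proof}

The next result is a form of the affine Skryabin theorem; compare \cite{Ras} for principal $f$. The strategy of comparing induced and coinduced modules is Arakawa's \cite{A07,A11}.

\begin{theorem}\label{thm:simple}
If $X$ is a simple Whittaker module for $\lv$, then $H^0(\aL(X))$ is a simple twisted $\W^k(\g,f)$-module. Its subspace of height zero is $E=X^\m$.
\end{theorem}

\begin{proof}
In height zero, the complex is the Chevalley--Eilenberg complex of $\m$ with coefficients in $X$. This gives the last assertion, and $E\neq0$ by local nilpotence.

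Let $E'\subseteq E$ be a non-zero subspace that is stable under parity and under the $J^a_0$ with $a\in\lv^f$. Filter $X$ by applying the filtration of $\U(\lv)\otimes\mathsf{A}$ to $E'$. This filtration is exhaustive because $X$ is simple. It vanishes in negative degrees because the generators of negative degree lie in $\theta(\m)$, and so annihilate $E'$.

Give $\Ind X$ the tensor product filtration. Give $\Coind X$ the filtration whose $p$-th term consists of the maps that raise the degree by at most $p$. Both modules are well filtered, by the Poincar\'e--Birkhoff--Witt theorem. Moreover, $\gr\Ind X$ is generated over $\ag^<$ by $\gr X$, and no non-zero vector of positive height in $\gr\Coind X$ is annihilated by $\ag^>$.

We first show that $E'=E$. The space $\gr X$ is generated by $E'$, which lies in $\Omega$. By \eqref{eq:split}, the height-zero part $\gr E$ of $\Omega$ is thus generated from $E'$ by $\lv^f$. But $J^a_0$ preserves $E'$, which lies in degree $0$, whereas its symbol $a_0$ has positive degree. Hence $\lv^f$ annihilates $E'\subseteq\gr X$, and $E'=E$ follows.

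In the same way, $\Omega(\Ind X)$ is generated from its height-zero part by the modes of $\g^f$ of positive height. By Proposition~\ref{prop:brst} and induction on the degree, $H^0(\Ind X)$ is generated by $E$.

Dually, suppose that a vector of $\Omega(\Coind X)$ is annihilated by the modes of $\g^f$ of negative height. By \eqref{eq:split}, it is annihilated by $\ag^>$ and by the neutral modes of negative height, so it has height zero. Taking symbols, we conclude that no non-zero vector of positive height in $H^0(\Coind X)$ is annihilated by all the $J^a_m$ of negative height. Every non-zero submodule of $H^0(\Coind X)$ therefore meets $E$.

Finally, $H^0$ is exact on well filtered modules. Thus $H^0(\aL(X))$ is a quotient of $H^0(\Ind X)$ and a submodule of $H^0(\Coind X)$. A non-zero submodule meets $E$, hence contains $E$, hence is everything.
\end{proof}

\subsection{Whittaker modules}\label{sec:whit}

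A Whittaker module that is generated by its invariants can be filtered as in the last proof. The proof of Proposition~\ref{prop:brst}(2) then shows that it has no higher $\m$-cohomology. The same follows for every Whittaker module $Y$, since $Y$ is an ascending union of iterated extensions of such modules. Hence $Y$ is injective among locally nilpotent $\m$-modules, and so
\begin{equation}\label{eq:cofree}
Y\cong\U(\m)^*\otimes Y^\m\qquad\text{as an $\m$-module.}
\end{equation}
Here $\U(\m)$ is graded by $\ad x$, and $\U(\m)^*$ is its graded dual. In particular, taking invariants is exact. Also, $\dim Y^{\m_\ev}$ is a fixed multiple of $\dim Y^\m$.

The same reasoning applies to $\lv_\ev$. Its Whittaker modules with finite-dimensional invariants form a gauged category, with
\[
Y_{\leq i}=\{y\in Y:\U(\m_\ev)_{>i}\,y=0\}.
\]
Indeed, $Y\mapsto Y_{\leq i}$ is exact by injectivity. The coproduct gives $V\otimes Y_{\leq i}\subseteq(V\otimes Y)_{\leq i+c}$ for some $c$. Applying this to $V^*\otimes(V\otimes Y)\to Y$ gives an inclusion in the other direction. By \eqref{eq:cofree},
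\begin{equation}\label{eq:count}
\dim Y_{\leq i}=\dim\U(\m_\ev)_{\leq i}\cdot\dim Y^{\m_\ev}.
\end{equation}

\begin{lemma}\label{lem:exist}
Let $N$ and $f$ be as in Main Theorem~\ref{m2}. This gauged category contains a simple $U\otimes\mathsf{A}_\ev$-module $X'$ with $\Ann_UX'=\Ann_UN$.
\end{lemma}

\begin{proof}
Write $U_0=\U(\lv_\ev)$, $J_0=\Ann N_0$ and $J=\Ann_UN$. Let $G$ be the quotient of $U_0\otimes\mathsf{A}_\ev$ by the left ideal generated by $\theta(\m_\ev)$. This is the module that Gan and Ginzburg \cite{GG} attach to the zero isotropic subspace, with $-\Phi_a$ acting as right multiplication by $a$. They show that it is free over the finite W-algebra $\W^{\mathrm{fin}}=G^{\m_\ev}$ and has no higher $\m_\ev$-cohomology.

For a simple $\W^{\mathrm{fin}}$-module $E_0$, the Whittaker module $X_0=G\otimes_{\W^{\mathrm{fin}}}E_0$ therefore has invariants $E_0$. It is simple, because every non-zero submodule has non-zero invariants. Its coinvariants under a lagrangian subspace of the $\Phi_a$ form the $U_0$-module that Skryabin's equivalence attaches to $E_0$.

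By the theorem of Losev, Premet and Ginzburg \cite{Los,Pre,Gin}, every primitive ideal whose associated variety is the orbit closure of $f$ is the annihilator of such a $U_0$-module, for some finite-dimensional simple $E_0$. Choose $E_0$ to realise $J_0$. Then $J_0X_0\neq X_0$, so $J_0X_0=0$ by simplicity. Hence $\Ann_{U_0}X_0=J_0$.

The algebra $U$ is free of finite rank over $U_0$. For any $U_0$-module $Z$, it therefore acts on $\Hom_{U_0}(U,Z)$ through a fixed homomorphism into a matrix algebra over $U_0$. So $\Hom_{U_0}(U,N_0)$ and $Y=\Hom_{U_0}(U,X_0)$ have the same annihilator $I$, and $U/I$ embeds into a matrix algebra over $U_0/J_0$. As $N$ embeds into the first of these modules, $I\subseteq J$. As $J\cap U_0\subseteq J_0$, we also have
\[
\GK U/I\leq\GK U_0/J_0\leq\GK U/J .
\]
A strict inclusion of primes lowers this dimension \cite[Ch.~3]{KL}, so $J$ is a minimal prime over $I$.

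Over $U_0\otimes\mathsf{A}_\ev$, the module $Y$ is the tensor product of $X_0$ and a finite-dimensional module. It thus lies in our category and has finite length. The annihilators in $U$ of its $U\otimes\mathsf{A}_\ev$-composition factors are primes containing $I$, and a product of them lies in $I$. One of them is therefore contained in $J$, and so equals $J$.
\end{proof}

\subsection{Characters}

\begin{proof}[Proof of Main Theorem~\ref{m2}]
Take $X'$ from Lemma~\ref{lem:exist}. Proposition~\ref{prop:rank} applies to both $N$ and $X'$. With \eqref{eq:count}, it gives
\[
\sfn[N]=\ch\aL(X')^{\m_\ev}\big/\dim(X')^{\m_\ev}.
\]
Let $X$ be a simple quotient of the $\U(\lv)\otimes\mathsf{A}$-module induced from $X'$. Over $U\otimes\mathsf{A}_\ev$, it is a finite sum of copies of $X'$ and $\Pi X'$, so we may replace $X'$ by $X$ in this ratio. It is a Whittaker module for $\lv$, because $\U(\m)$ is finite over $\U(\m_\ev)$. By \eqref{eq:cofree}, we may also replace $\m_\ev$ by $\m$.

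Put $\mathcal{W}=H^0(\aL(X))$. This module is simple, with top space $E=X^\m$, by Theorem~\ref{thm:simple}. Proposition~\ref{prop:brst}(3) now gives \eqref{eq:m2}. The last assertion follows from Lemma~\ref{lem:cusp} and \eqref{eq:m1}.
\end{proof}

\begin{example}
Let $\lv=\g$ be $\mathfrak{sl}_{n+1}$ or $\mathfrak{sp}_{2n}$, and let $N$ be cuspidal. Then $f$ is minimal \cite{Mat} and $\dim\mathbb{O}_f=2n$. Up to normalisation, the unique string function is $\ch\mathcal{W}/\eta(q)^{2n}$. For $\mathfrak{sl}_{n+1}$ at non-critical levels, this is the formula of \cite{Kaw}.

For $\g=\mathfrak{osp}(1|2)$ and $f\neq0$, the space $\g/\g^f$ has dimension $(2|1)$. If $\omega$ is the odd simple root, then
\[
Z_f=\prod_{n\geq1}\frac{1+q^n}{(1-q^n)^2}\qquad\text{and}\qquad
Z_f=\prod_{n\geq1}\frac{1+z^\omega q^{n-1/2}}{(1-q^n)^2},\quad z^{2\omega}=1,
\]
in the Neveu--Schwarz and Ramond sectors, respectively. The $N=1$ module $\mathcal{W}$ lies in the opposite sector. Both facts agree with the second main theorem of \cite{KR1}.
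\end{example}

\section{Application to $\Lk$-modules}\label{sec:simple}

Until Section~\ref{sec:last}, $\g$ is a simple Lie algebra whose long roots have squared length $2$, and $f\neq0$ is any nilpotent element. (The case $f=0$ of Main Theorem~\ref{m3}(1) is trivial.) We choose the positive roots so that $x\in\h$ is dominant, and put $\kappa=k+h^\vee$.

Let $H_f^\bullet(M)$ be the cohomology of the \emph{untwisted} complex $M\otimes\mathsf{F}$, and put $H_f=H^0_f$. It is graded by conformal weight, to which a vector of $M$ of grade $n$ and weight $\nu$ contributes $n-\nu(x)$. We write $\ch\W=\sum_np_nq^n$ for the character of $\W^k(\g,f)$, which is independent of $k$. For an integral weight $\lambda$, let $\psi_\lambda$ be the virtual character given by Weyl's formula. A bar denotes the substitution $e^\nu\mapsto q^{-\nu(x)}$.

\subsection{Jantzen sums}

We use two known results, both valid for all $k$.
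\begin{itemize}
\item (Arakawa \cite[Sec.~4]{A15}.) If $M$ is a non-negatively graded level-$k$ module with finite-dimensional components, then $H^i_f(M)=0$ for $i\neq0$. If $M$ is the Weyl module whose top space has highest weight $\lambda$ and grade $n$, then $\ch H_f(M)=q^n\overline{\psi_\lambda}\ch\W$.
\item (Gorelik and Kac \cite{GK}.) The Jantzen filtration $\V^k(i)$ of $\V^k(\g)$, obtained by varying the level, satisfies $\sum_{i\geq1}\ch\V^k(i)=\Theta_\kappa\ch\V^k(\g)$, where
\begin{equation}\label{eq:GK}
\Theta_\kappa=\sum_{\alpha,m,n}\psi_{-m\alpha}\,q^{mn}+\delta_{\kappa,0}\dim\h\sum_{m,n\geq1}q^{mn}.
\end{equation}
The first sum is over all roots $\alpha$ and integers $m,n\geq1$ with $n\kappa+(\rho,\alpha)=\frac12m(\alpha,\alpha)$. This is their vacuum determinant formula, read one zero at a time.
\end{itemize}

The following passage to the reduction also appears in \cite[Sec.~4]{ADS}.

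\begin{lemma}\label{lem:jantzen}
We have $\sum_{i\geq1}\ch H_f(\V^k(i))=\overline{\Theta_\kappa}\ch\W$. In particular, $\overline{\Theta_\kappa}$ contains no negative powers of $q$.
\end{lemma}

\begin{proof}
For dominant $\lambda$ and $n\geq0$, call $(\lambda,n)$ \emph{linked} if $(\lambda,\lambda+2\rho)=2\kappa n$. Each non-zero term of \eqref{eq:GK} is $\pm\psi_\lambda q^n$ for a linked pair. Fix a bound $b$. Linked pairs have $|\lambda|=O(\sqrt n)$, so there is an $n_b$ such that $n-\lambda(x)>b$ for those with $n\geq n_b$.

Consider the non-negatively graded modules with finite-dimensional components on which the Casimir operator of $\ag$ vanishes. These include the $\V^k(i)$ and the linked Weyl modules. Each has an exhaustive ascending filtration whose factors are quotients of linked Weyl modules. If it vanishes in grades below $n_b$, then its reduction therefore vanishes in conformal weights at most $b$.

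Each such module $M$ also has a finite filtration whose factors are simple or vanish in grades below $n_b$. By exactness, $\ch H_f(M)$ up to $q^b$ is thus a linear function of $\ch M$ below $q^{n_b}$. Evaluating this function on linked Weyl modules gives the formula. The last claim holds because $H_f(\V^k(i))\subseteq\W^k(\g,f)$.
\end{proof}

\subsection{The degree of the vacuum determinant}

We now work over $R=\CC[K]$. Let $\V_R$ be the vacuum module over $R$ and put $\W_R=H_f(\V_R)$. Define
\[
\Psi=\sum_{j\geq0}(2j+1)\dim\g^f_{-j}\sum_{m\in j+1+\ZZ_{\geq0}}\frac{q^m}{1-q^m}.
\]
The next proof is a version of the free-field limit of Creutzig and Linshaw \cite{CL}.

\begin{lemma}\label{lem:degree}
We have $H^i_f(\V_R)=0$ for $i\neq0$, and the weight-$n$ subspace $\W_{R,n}$ is free of rank $p_n$. There are a basis $(v_i)$ of $\W_{R,n}$ and products of modes $u_i\colon\W_{R,n}\to\W_{R,0}=R$, for $1\leq i\leq p_n$, such that $D_n=\det(u_iv_{i'})$ is non-zero and
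\[
\sum_n\deg D_n\,q^n=\Psi\ch\W .
\]
\end{lemma}

\begin{proof}
By \cite[Secs.~2 and 4]{KW04}, the complex is the tensor product of a complex with cohomology $R$ and a subcomplex $C'$. The latter is freely generated by the $\Phi_a$, the $\varphi^a$, and the ghost-corrected currents $\hat a$ with $a\in\g_{\leq0}$. This decomposition is polynomial in the level.

Filter $C'$ by giving a generator of conformal weight $\Delta$ the degree $2\Delta-1$, as before. Give $\partial$ degree $0$ and $K$ degree $2$. All degrees are non-negative. The only non-zero brackets of generators in $\gr C'$ are $[\hat a{}_\lambda\hat b]=K(a,b)\lambda$, for $a,b\in\g_0$, and those of the $\Phi_a$. Put $\varphi(v)=\sum_a(v,a)\varphi^a$. The formulae for $\mathsf{d}$ in \cite[Sec.~2]{KW04} have leading terms
\[
\mathsf{d}_0\hat a=\pm\varphi([f,a])+K\partial\varphi(a),\qquad
\mathsf{d}_0\Phi_a=\pm\varphi([f,a]),\qquad\mathsf{d}_0\varphi^a=0 .
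\]
So $\gr C'$ is the supersymmetric algebra of a two-term complex of free $R[\partial]$-modules. Its differential is split surjective, because $\ad f\colon\g_j\to\g_{j-1}$ is surjective for $j\leq\frac12$.

We can write down the kernel. For $a^{(0)}=a\in\g^f_{-j}$, define $a^{(i)}$ in the $\mathfrak{sl}_2$-module generated by $a$ by $[f,a^{(i+1)}]=a^{(i)}$ and $a^{(i)}\in\g_{i-j}$. With suitable signs, the kernel is freely generated by
\[
\tilde a=\sum_{0\leq i\leq j}\pm(K\partial)^i\,\widehat{a^{(i)}}\ \pm\ (K\partial)^{j+1/2}\,\Phi_{a^{(j+1/2)}},
\]
where the last term is present only for $j\notin\ZZ$. The spectral sequence now gives the vanishing. It also shows that the $\tilde a$ lift to free generators of $\W_R$ of degree $2j+1$.

Only the final term of $\tilde a$ contributes to brackets. Generators with different $j$ therefore commute in $\gr\W_R$, while for $a,b\in\g^f_{-j}$,
\[
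[\tilde a_m,\tilde b_{m'}]=c_j\,K^{2j+1}\binom{m+j}{2j+1}\bigl((\ad e)^{2j}a,b\bigr)\,\delta_{m+m',0},\qquad c_j\neq0 .
\]
This pairing is non-degenerate for $m\geq j+1$.

Let the $v_i$ be the ordered monomials in creation modes, applied to the vacuum, and let $\delta_i$ be their degrees. Let the $u_i$ be the corresponding monomials in the dual annihilation modes. Then $u_iv_{i'}$ is a polynomial in $K$ of degree at most $\frac12(\delta_i+\delta_{i'})$. The coefficients of these powers of $K$ form an invertible diagonal matrix. Hence $\deg D_n=\sum_i\delta_i$. Finally, the number of occurrences of a given creation mode of weight $m$, among all monomials, has generating function $q^m(1-q^m)^{-1}\ch\W$.
\end{proof}

\subsection{Simplicity}

The two lemmas are linked by the following identity, proved in Appendix~\ref{app}.

\begin{proposition}\label{prop:sum}
Fix $b>0$. For every sufficiently large integer $T$, there is a constant $c_T$ such that
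\[
\sum_{|\kappa|\leq T}\overline{\Theta_\kappa}=c_T+\Psi+O(q^b).
\]
Only finitely many $\kappa$ contribute to each coefficient on the left.
\end{proposition}

\begin{proof}[Proof of Main Theorem~\ref{m3}(1)]
The Shapovalov form embeds $\V_R$ into its contragredient module $\V_R^\vee$. The cokernel is the direct sum, over $k$, of its $(K-k)$-primary parts. The kernels of the powers of $K-k$ filter such a part, with factors $\V^k(i)$ for $i\geq1$. The cokernel, and hence $\V_R^\vee$, therefore has cohomology only in degree $0$.

Put $\W'=H_f(\V_R^\vee)$. The long exact sequence for multiplication by $K-k$, together with Arakawa's vanishing theorem, shows that $\W'$ is torsion-free and that
\[
\W'/(K-k)\W'=H_f(\V^k(\g)^\vee).
\]
After localising at $K=k$, the modules $\W_{R,n}\subseteq\W'_n$ are thus free of rank $p_n$. By Lemma~\ref{lem:jantzen}, the lengths $t_n(k)$ of their quotients satisfy $\sum_nt_n(k)q^n=\overline{\Theta_\kappa}\ch\W$.

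The operators $u_i$ also act on the $\W_R$-module $\W'$. They define a map $u\colon\W'_n\to(\W'_0)^{p_n}$. Its determinant vanishes at $K=k$ to order
\[
\epsilon_n(k)=\operatorname{ord}_kD_n-t_n(k)+p_nt_0(k)\geq0 .
\]
For large $T$, Proposition~\ref{prop:sum} and Lemma~\ref{lem:degree} give
\[
\sum_{|\kappa|\leq T}t_0(k)=c_T\qquad\text{and}\qquad\sum_{|\kappa|\leq T}t_n(k)=c_Tp_n+\deg D_n .
\]
Hence $\sum_{|\kappa|\leq T}\epsilon_n(k)=0$ for all large $T$. Since the terms are non-negative, every $\epsilon_n(k)$ is zero.

It follows that $u$ is injective on $H_f(\V^k(\g)^\vee)_n$, for all $k$ and $n$. By exactness, $H_f(\Lk)$ is both a submodule of $H_f(\V^k(\g)^\vee)$ and a quotient of $\W^k(\g,f)$. Take a non-zero vector of $H_f(\Lk)$, and let $n$ be the largest conformal weight among its components. Some $u_i$ sends this vector to a non-zero vector of weight $0$, that is to a non-zero multiple of the vacuum. Every non-zero ideal is therefore the whole algebra.
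\end{proof}

\subsection{Relaxed $\Lk$-modules}\label{sec:last}

We return to the setting of Main Theorem~\ref{m2}, so $\g$ may be a superalgebra.

\begin{proof}[Proof of Main Theorem~\ref{m3}(2)]
Let $\mathsf{I}$ be the kernel of $\V^k(\g)\to\Lk$. Its modes of height zero act on the top space of any $\aL(Y)$ through elements of $\U(\lv)$ that do not depend on $Y$. These elements annihilate $N$. They therefore annihilate the Whittaker module $X$ used to define $\mathcal{W}$.

We claim that every mode $v$ of $\mathsf{I}$ annihilates $X\subseteq\aL(X)$. This is known for heights $\leq0$. If $v$ has positive height, then its brackets with $\ag^>$ are combinations of modes of $\mathsf{I}$ of smaller height. By induction, $\ag^>$ annihilates $vX$, and so $vX=0$.

The joint kernel of the modes of $\mathsf{I}$ is a submodule containing $X$. Thus $\aL(X)$ is an $\Lk$-module, as is its spectral flow by $x$. The action on the cohomology $\mathcal{W}$ therefore factors through $H_f(\Lk)$. In particular, this algebra is non-zero. When $\g$ is a Lie algebra, it is $\W_k(\g,f)$ by part (1).
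\end{proof}

\appendix

\section{Summing the Jantzen characters over all levels}\label{app}

We keep the notation of Section~\ref{sec:simple}. Let $\pi$ be the product of the positive roots that vanish on $x$. This is a harmonic polynomial on $\h$. For a power series $G$ on $\h$, with component $G'$ of degree $\deg\pi$, put
\[
\Lambda(G)=\int G'\pi\Big/\int\pi^2,
\]
where the integrals are taken against the Gaussian measure on $\h_{\mathbb{R}}$.

For $j>0$, let $\ell_j$ be the sum of the roots $\beta$ with $\beta(x)=j$. It is orthogonal to the factors of $\pi$. Hence $\ell_j\pi$ is harmonic, and so is orthogonal to all polynomials of lower degree. This gives
\begin{equation}\label{eq:harm}
\Lambda(\ell_jG)=0\qquad\text{for all}\ G .
\end{equation}
Finally, let $\uu=\bigoplus_{i\in\ZZ_{>0}}\g_i$ and let $\Delta_\uu$ be its set of roots.

\begin{lemma}\label{lem:identity}
For each $j>0$, we have $\sum_{\alpha\in\Delta_\uu}\ell_j(\alpha^\vee)\,\Lambda(s_\alpha\pi)=2j\dim\g_j$.
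\end{lemma}

\begin{proof}
Write $\ell=\ell_j$ and $r=2j\dim\g_j$. Let $\mathsf{G}$ be the connected subgroup of the adjoint group with Lie algebra $\bigoplus_{i\in\ZZ}\g_i$, and let $W'$ be its Weyl group. Let $\mathsf{P}\subseteq\mathsf{G}$ be the parabolic subgroup with nilradical $\uu$.

The element $e$ is even for $\mathsf{G}$. Hence $\dim\mathsf{G}e=2\dim\uu$ and $\mathsf{G}e\cap\uu=\mathsf{P}e$, and the proper map $\mathsf{G}\times_{\mathsf{P}}\uu\to\g$ has image $\overline{\mathsf{G}e}$ \cite[Sec.~7.1]{CM}.

For $y\in\uu$, with component $y_1\in\g_1$, put
\[
\delta(y)=\det\bigl((\ad y_1)^{2j}\colon\g_{-j}\to\g_j\bigr).
\]
This is a $\mathsf{P}$-semi-invariant of degree $r$ and weight $2\ell$, and $\delta(e)\neq0$. The divisor $\mathsf{G}\times_{\mathsf{P}}\{\delta=0\}$ therefore maps into the boundary of $\mathsf{G}e$. Since orbits have even dimension, this boundary has codimension at least $2$. The push-forward of the divisor class is thus zero.

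Apply the localisation formula for the product of the maximal torus and the dilations of $\uu$, writing $t$ for the weight of the latter. It gives
\[
\sum_{w\in W'}w\left(\frac{2\ell+rt}{\prod_{\alpha\in\Delta_\uu}\alpha(\alpha+t)}\right)=0 .
\]
Take the coefficient of $t$ and multiply by the $W'$-invariant $\pi^2\prod_{\alpha\in\Delta_\uu}\alpha^2$. We find that $r\pi^2$ and $\sum_{\alpha\in\Delta_\uu}2\ell\pi^2/\alpha$ have the same $W'$-average. Now,
\[
\frac{2\ell\pi^2}{\alpha}=\ell(\alpha^\vee)\,\pi\,s_\alpha\pi+2\ell\pi\,\frac{\pi-s_\alpha\pi}{\alpha}+\frac{(\ell+s_\alpha\ell)\,\pi\,s_\alpha\pi}{\alpha}.
\]
The last term is odd under $s_\alpha\in W'$, so its average is zero. The middle term is a polynomial whose integral vanishes, by \eqref{eq:harm}. Integrating the averages proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sum}]
Let $T$ exceed the Coxeter number $\mathsf{h}$ and put $T_\alpha=2T/(\alpha,\alpha)\in\ZZ$. Write $\Theta=\sum_{|\kappa|\leq T}\Theta_\kappa$. A triple in \eqref{eq:GK} contributes to $\Theta$ precisely when $1\leq m\leq nT_\alpha+\rho(\alpha^\vee)$. After substitution, its order in $q$ tends to infinity with $n$. This proves the finiteness claim and justifies the rearrangements below.

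We refine the substitution to $e^\nu\mapsto q^{-\nu(x)}e^{-\nu(\zeta)}$, where $\zeta\in\h$ is a formal variable. The Weyl denominator $A=\sum_w\operatorname{sgn}(w)e^{w\rho}$ becomes
\[
A=A_0\,\pi\,(1+\ell+\cdots),\qquad\ell=-\sum_{j>0}\Bigl(\frac12+\frac{q^j}{1-q^j}\Bigr)\ell_j .
\]
Here the dots denote terms of degree at least $2$ in $\zeta$, and $A_0\in\CC(\!(q^{1/2})\!)$ has order $-\rho(x)$. Consequently, $\Lambda(AG)=A_0G(0)$ for every power series $G$. In particular, $\overline\Theta=\Lambda(A\Theta)/A_0$.

For a pair $(\alpha,n)$, put $d=n+\alpha(x)$ and $y=q^de^{\alpha(\zeta)}$. Insert Weyl's formula into \eqref{eq:GK}, replace $w\alpha$ by $\alpha$, and sum over $m$. The result is
\begin{equation}\label{eq:geom}
A\Theta=\sum_{\alpha,n}\frac{y}{1-y}\,(A-B_{\alpha,n})+A\dim\h\sum_{n\geq1}\frac{q^n}{1-q^n},
\end{equation}
where
\[
B_{\alpha,n}=\sum_w\operatorname{sgn}(w)\,e^{w\rho}\,y^{\,nT_\alpha+w\rho(\alpha^\vee)} .
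\]
We apply $\Lambda/A_0$ to four groups of terms. Below, ``constant'' means independent of $q$.

\emph{Terms with $A$ and $d\neq0$.} Together with the last sum in \eqref{eq:geom}, these give $\sum_{d\neq0}n_d\,q^d/(1-q^d)$, where $n_d=\sum_{n\geq1}\dim\g_{d-n}$. Up to a constant, this is $\sum_{d>0}(n_d-n_{-d})\,q^d/(1-q^d)$. Consider an $\mathfrak{sl}_2$-summand of $\g$ of spin $j\in d+\ZZ$. It contributes $2j+1$ to $n_d-n_{-d}$ if $d>j$, and $2d$ if $0<d\leq j$. Up to a constant, the total is therefore
\begin{equation}\label{eq:main}
\Psi+\sum_{d>0}2d\dim\g_d\,\frac{q^d}{1-q^d}.
\end{equation}

\emph{Terms with $d=0$.} There is one such term for each $\alpha\in-\Delta_\uu$. For it, $B_{\alpha,n}=e^{nT_\alpha\alpha(\zeta)}A(s_\alpha\zeta)$ and $y/(1-y)=-1/\alpha-\frac12+\cdots$. Its component of degree $\deg\pi$, divided by $A_0$, is thus
\[
-\tfrac12(\pi-s_\alpha\pi)+nT_\alpha\,s_\alpha\pi-\ell(\alpha^\vee)\,s_\alpha\pi-\ell\,\frac{\pi-s_\alpha\pi}{\alpha}.
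\]
The first two summands contribute constants, and the last contributes zero by \eqref{eq:harm}. By Lemma~\ref{lem:identity}, the third summands contribute
\[
\sum_{\alpha\in\Delta_\uu}\ell(\alpha^\vee)\Lambda(s_\alpha\pi)=\text{constant}-\sum_{j>0}2j\dim\g_j\,\frac{q^j}{1-q^j}.
\]
This cancels the sum in \eqref{eq:main}.

\emph{Terms with $B_{\alpha,n}$ and $d>0$.} Each has order at least $d(nT-\mathsf{h})$, because $x$ is dominant. Their sum is therefore $O(q^b)$ for large $T$.

\emph{Terms with $B_{\alpha,n}$ and $d<0$.} These come from a finite set of pairs $(\alpha,n)$ that is independent of $T$. Their sum has the form $\sum_cq^{cT}G_c(T)$. Here $c$ runs over finitely many negative numbers, and each $G_c$ is a fixed polynomial with coefficients in $\CC(\!(q^{1/2})\!)$.

Suppose that some $G_c$ is non-zero, and take the smallest such $c$. The lowest power of $q$ in $G_c$ has a coefficient that is a non-zero polynomial in $T$. For large $T$, it produces a negative power of $q$ in $\overline\Theta$ that no other term can cancel. This contradicts Lemma~\ref{lem:jantzen}. All the $G_c$ therefore vanish, which completes the proof.
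\end{proof}

\end{document}
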